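\documentclass[11pt]{article}
\usepackage[a4paper,margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{remark}{Remark}

\def\E{{\mathbb E}}
\def\P{{\mathbb P}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\DeclareMathOperator{\Var}{Var}

\begin{document}

\title{Depth First Search and long cycles\\ in an Eulerian digraph}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that an Eulerian digraph with average degree $d$ contains a directed cycle of length at least a constant times $d/\log\log d$. This establishes a 1996 conjecture of Bollob\'as and Scott up to the factor $\log\log d$. The best earlier bound known to us in terms of $d$ alone is of order $\sqrt d$. A weighted form of the result shows that every Eulerian digraph on $n$ vertices has a fractional decomposition into $O(n\log\log n)$ cycles.
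\end{abstract}

\section{Introduction}

A classical theorem of Erd\H{o}s and Gallai \cite{EG} says that a graph with average degree $d\ge2$ has a cycle of length at least $d$. Transitive tournaments show that nothing of the kind holds for general digraphs. The natural class to consider is that of \emph{Eulerian} digraphs, in which every vertex has equal in-degree and out-degree. Bollob\'as and Scott \cite{BS} conjectured that an Eulerian digraph with $n$ vertices and $dn$ arcs has a directed cycle of length $\Omega(d)$. Huang, Ma, Shapira, Sudakov and Yuster \cite{HMSSY} found cycles of length $\Omega(\sqrt d)$ and $\Omega(d^2/n)$. Knierim, Larcher, Martinsson and Noever \cite{KLMN} partitioned the arcs into $O(n\log\Delta)$ cycles, where $\Delta$ is the maximum degree, which gives a cycle of length $\Omega(d/\log\Delta)$. More is known for paths. Janzer, Sudakov and Tomon \cite{JST} went past the exponent $1/2$, and Knierim, Larcher and Martinsson \cite{KLM} reached $d/(\ln d+1)$; see also the remark in Section~\ref{sec:strategy}. These results on paths give no way to close the path into a cycle.

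Our starting point is the Depth First Search algorithm (DFS). It maintains a simple path, prolongs it whenever an unvisited vertex is available, and shortens it otherwise. Krivelevich and Sudakov \cite{KS} used it to find long paths in sparse random graphs. Enriquez, Faraud and M\'enard \cite{EFM} then described the whole evolution of this path, using two observations. The first is that the discarded vertices have no edge towards the unvisited ones. The second is that the progress of the path is governed by a survival probability, seen as a function of the proportion of vertices still available.

\bigskip

We apply the DFS to deterministic digraphs. The first observation lets us cut a digraph with no long cycle into pieces with no very long path. We then make the vertices available at random, which gives survival probabilities resembling the one in the second observation. Throughout, digraphs are finite and have no loops or repeated arcs, but opposite arcs are allowed. Eulerian digraphs need not be connected. Paths and cycles are directed and simple, the average degree is the number of arcs divided by the number of vertices, and $\log$ is the logarithm in base $2$.

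\begin{theorem}\label{th:longest}
Every Eulerian digraph with average degree $d\ge4$ contains a cycle of length at least
\[
\frac{d}{48\,(10+\log\log d)}.
\]
If its arcs can be partitioned into cycles of length at most $d/(96\log\log d)$, then it contains a cycle of length at least $d/960$.
\end{theorem}

The first bound improves the order of both $\sqrt d$ and $d/\log\Delta$, and it improves that of $d^2/n$ when $d=o(n/\log\log n)$. A complete digraph has no cycle longer than $d+1$, so the correct exponent of $d$ in the problem is $1$. We do not prove the conjecture in full, as we could remove the factor $\log\log d$ only under the extra assumption in the second statement.

\section{The Depth First Search algorithm and the weighted bound}

From now on, $D$ is an Eulerian digraph with vertex set $V=\{1,\dots,n\}$. Its arcs can be partitioned into cycles, and we call such a partition a \emph{cycle decomposition}. In particular, each connected component of $D$ is strongly connected.

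\subsection{The Depth First Search algorithm}\label{sec:dfs}

Suppose that $D$ is strongly connected. With the vocabulary of \cite{EFM}, the state of the DFS at step $i$ is a partition of $V$ into
\begin{itemize}
\item an ordered list $A_i$ of \emph{active} vertices,
\item a set $S_i$ of \emph{sleeping} vertices,
\item a set $R_i$ of \emph{retired} vertices.
\end{itemize}
At step $0$ the root $1$ is active and all other vertices are sleeping. If the last vertex of $A_i$ has a sleeping out-neighbor, then the smallest such neighbor \emph{wakes up}: it becomes a child of that vertex and is appended to the list. Otherwise the last vertex of $A_i$ retires. The algorithm ends when no vertex is active.

This builds a spanning tree with arcs directed away from the root. We write $X(v)$ for the height of $v$ in this tree, and we count each vertex among its own ancestors and descendants. The following properties are immediate from the rules.
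\begin{itemize}
\item[(D1)] The list $A_i$ is the tree path from the root to the last vertex of $A_i$.
\item[(D2)] No arc goes from $R_i$ to $S_i$.
\item[(D3)] The proper descendants of $v$ are the vertices that wake up while $v$ is active.
\end{itemize}

\subsection{The weighted bound}

Give each arc $e$ a weight $w(e)\ge0$. The weight of a path, of a cycle or of a digraph is the sum of the weights of its arcs. Our main result bounds the total weight of $D$.

\begin{theorem}\label{th:main}
Let $k\ge2$ be an integer and let $0<b\le c$. Suppose that every cycle of $D$ has at most $k$ arcs and weight at most $c$. Suppose also that $D$ has a cycle decomposition $\cC$ whose cycles have weight at most $b$. Then
\[
w(D)\le 48\,n\,\bigl(10\,c+b\log\log k\bigr).
\]
\end{theorem}

One can always take $b=c$. To deduce Theorem~\ref{th:longest}, take $w\equiv1$ and let $c=k$ be the length of a longest cycle. We may assume $k\le d$, and then
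\[
d\le480\,k+48\,b\log\log d.
\]
The choice $b=k$ gives the first statement. For the second one, let $b$ be the largest length in the given partition, so that the last term is at most $d/2$.

Bollob\'as and Scott \cite{BS} also conjectured that $D$ has a decomposition into $O(n)$ cycles. A proof of the undirected counterpart, which is due to Erd\H{o}s and Gallai as a conjecture, was recently announced in \cite{O}. Theorem~\ref{th:main} gives the following bound for the fractional form of the directed problem.

\begin{corollary}
If $n\ge2$, there are numbers $x_C\ge0$, indexed by the cycles of $D$, such that $\sum_{C\ni e}x_C=1$ for every arc $e$ and $\sum_Cx_C\le48\,n\,(10+\log\log n)$.
\end{corollary}

\begin{proof}
By linear programming duality, the least possible value of $\sum_Cx_C$ is the maximum of $y(D)$ over the real weightings $y$ such that $y(C)\le1$ for all cycles $C$. Fix such a $y$, and let $F$ be a spanning Eulerian subdigraph of $D$ of maximum $y$-weight. No cycle of $F$ has negative weight, since removing it would increase $y(F)$. Let $\pi(v)$ be the least $y$-weight of a walk in $F$, possibly with no arc, that ends at $v$. The weights $w(uv)=y(uv)+\pi(u)-\pi(v)$ are non-negative on $F$, and $w(C)=y(C)$ for every cycle $C$ of $F$. Hence $y(D)\le y(F)=w(F)$, and we apply Theorem~\ref{th:main} to $F$ with $b=c=1$ and $k=n$.
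\end{proof}

\section{Survival probabilities and strategy of the proof}

The bound of Theorem~\ref{th:main} can be summed over the connected components, so we assume that $D$ is strongly connected and that $w(D)>0$. We fix
\begin{equation}\label{eq:const}
N=\lceil\log(4k^4)\rceil,\qquad L=\lceil\log(24N)\rceil,\qquad\theta=3\,(c+Lb).
\end{equation}
In Section~\ref{sec:layers} we choose a subfamily $\cC'$ of $\cC$. We denote by $D'$ the digraph on $V$ formed by the arcs of the cycles in $\cC'$.

\subsection{Admissible paths and survival probabilities}

Let $(U_x)_{x\in V\cup\{*\}}$ be independent \emph{marks}, uniformly distributed on $[0,\theta]$, where $*$ is an extra symbol. Consider a path $(v_0,\dots,v_r)$ of $D'$ with $r\ge0$, and let $w_i$ be the weight of its part $(v_0,\dots,v_i)$. For real $s$ and $t$, we call this path \emph{$(s,t)$-admissible} if
\begin{equation}\label{eq:adm}
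U_{v_i}\le s+w_i\quad\text{for }1\le i\le r,\qquad\text{and}\qquad U_*+t\le s+w_r.
\end{equation}
Thus $s/\theta$ is the proportion of vertices available at the start of the path, and this proportion increases along the path. The second condition asks the path to survive until it has weight about $t$. No condition is placed on the mark of $v_0$.

Let $\mathbf E_v(s,t)$ be the event that some $(s,t)$-admissible path starts at $v$. The \emph{survival probability} of $v$ and its average are
\[
\rho_v(s,t)=\P\bigl(\mathbf E_v(s,t)\bigr),\qquad
\bar\rho_v(t)=\frac3\theta\int_{\theta/3}^{2\theta/3}\rho_v(s,t)\,\mathrm ds.
\]
Lowering a mark can only help the event $\mathbf E_v(s,t)$. The \emph{influence} of $x\in V\cup\{*\}$ on this event is therefore a non-negative number,
\[
I_v(x;s,t)=\P\bigl(\mathbf E_v(s,t)\mid U_x=0\bigr)-\P\bigl(\mathbf E_v(s,t)\mid U_x=\theta\bigr).
\]
Here conditioning on the value of a mark means substituting that value. We drop $t$ from the notation when it is fixed.

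Finally, we say that a cycle is \emph{decided at $t$} if either all its vertices satisfy $\bar\rho_v(t)>2/3$, or all its vertices satisfy $\bar\rho_v(t)<1/3$. Otherwise it is \emph{undecided at $t$}.

\subsection{Strategy of the proof}\label{sec:strategy}

We first slice the DFS tree into layers. Property (D2) shows that the cycles lying within one layer can be made to carry half of the weight, and that their union $D'$ has no path with more than $3k^4$ arcs. This is Lemma~\ref{lem:layers}. It confines the relevant values of $t$ to an interval of length $O(k^4\theta)$.

We then prolong admissible paths backwards, one arc at a time. An in-neighbor $u$ of $v$ can lie on a path starting at $v$ only near its beginning, as it closes a cycle. A large mark at $u$ therefore forces admissible paths to avoid $u$. This compares $\rho_u$ with $\rho_v$, with a gain in $s$ and an error made of two influences (Lemma~\ref{lem:arc}). The errors at a vertex are bounded in total by the derivative of its survival probability, whatever its degree (Lemma~\ref{lem:russo}).

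Going once around a cycle brings us back to the same vertex with a net gain. In a dense family of cycles the gains outweigh the errors, unless the survival probabilities hardly vary for $s\in[\theta/3,2\theta/3]$. They must then be close to $0$ or $1$. As a result, the undecided cycles carry only a fraction $O(2^{-L})$ of the weight (Lemma~\ref{lem:undecided}).

In Section~\ref{sec:end} we give each vertex a \emph{pinning point} $t_v$ where $\bar\rho_v(t_v)=1/2$, and we repeatedly halve the range of these points. Each halving loses only the undecided cycles. After $N$ halvings the remaining pinning points are so close that every cycle is undecided, a contradiction. The losses are affordable once $2^L$ is a large multiple of $N$, which explains the term $\log\log k$.

\begin{remark}
The DFS was already applied to Eulerian digraphs in \cite{HMSSY}. Cutting a graph with no long cycle into simpler pieces is in the spirit of the hyperstability results for undirected graphs, see \cite{CMW}. Lemma~\ref{lem:russo} is a form of Russo's formula \cite{R}, combined with the Efron--Stein inequality \cite{ES}. The change of starting vertex in Lemma~\ref{lem:arc} was suggested by our recollection of a 2026 argument by random orderings for the Erd\H{o}s--S\'os conjecture. As we remember it, Mubayi and Verstraete gave an Eulerian version that yields paths of length $d$. We have not checked this attribution, and the proof below does not depend on it.
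\end{remark}

\section{The proof itself}

\subsection{Layers of the DFS tree}\label{sec:layers}

For $\cA\subseteq\cC$, we write $w(\cA)$ for the total weight of its cycles and $V(\cA)$ for the set of their vertices.

\begin{lemma}\label{lem:layers}
There is a subfamily $\cC'\subseteq\cC$ with $w(\cC')\ge w(D)/2$ whose union $D'$ has no path with more than $3k^4$ arcs.
\end{lemma}

\begin{proof}
Run the DFS on $D$. Suppose that $v\in R_i$ and that $A_i$ is not empty. Follow a path from $v$ to the root, and stop when it first leaves $R_i$. By (D2), we obtain a path from $v$ to a vertex of $A_i$ whose other vertices all lie in $R_i$. We call it a \emph{return path at step $i$}. We begin with three facts about the tree.

\medskip

\emph{(i) Every vertex $v$ other than the root has a path with fewer than $k$ arcs to a proper ancestor $a$ such that $X(a)>X(v)-k$.}

Take a return path from $v$ just after $v$ retires. By (D1), it ends at a proper ancestor $a$. Together with the tree path from $a$ to $v$ it forms a cycle, so both paths have fewer than $k$ arcs.

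\medskip

\emph{(ii) Every arc $uv$ satisfies $X(v)>X(u)-k$.}

This is clear if $v$ is a descendant of $u$. If $v$ is an ancestor of $u$, it holds because the arc closes a cycle with the tree path from $v$ to $u$.

In the remaining case, let $z$ be the last common ancestor of $u$ and $v$, and let $u'$ be the child of $z$ that is an ancestor of $u$. By (D2), the vertex $v$ wakes up before $u$ retires. By (D3), it does not wake up while $u'$ is active. Hence it wakes up before $u'$. At the step $i$ just before $u'$ wakes up, the list $A_i$ ends at $z$, the vertex $v$ is retired, and the tree path from $u'$ to $u$ is sleeping. A return path from $v$ at step $i$ ends at an ancestor $a$ of $z$. It forms a cycle with the tree path from $a$ to $u$ and the arc $uv$. Therefore $X(u)-k<X(a)\le X(z)<X(v)$.

\medskip

\emph{(iii) Every cycle has a vertex that is an ancestor of all its vertices.}

Let $z$ be the vertex of the cycle that becomes active first. Just after $z$ retires, the vertices of the cycle that descend from $z$ are retired, and the others are sleeping by (D3). If there were any others, an arc of the cycle would contradict (D2).

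\medskip

Put $H=2k^2$. Given $r\in\{0,\dots,H-1\}$, partition $V$ into \emph{layers} according to the value of $\lfloor(X(v)+r)/H\rfloor$. By (ii), the heights on a cycle differ by less than $k^2$. Each cycle is therefore contained in a single layer for at least half of the values of $r$. By averaging, we can fix $r$ so that the family $\cC'$ of cycles of $\cC$ contained in a single layer has weight at least $w(D)/2$.

Let $\gamma$ be a path of $D'$ from $x$ to $y$. It lies in one layer, whose smallest height we call $h$. By (iii), the two ends of each arc of $\gamma$ have the same ancestor at height $h$. So $x$ and $y$ have a common ancestor $z$ at height $h$.

Starting from $y$, apply (i) as long as the current height exceeds $h$. After at most $H$ applications we reach an ancestor $a$ of $z$ with $X(a)>h-k$. From $a$, follow the tree down to $x$. This gives a walk in $D$ from $y$ to $x$ with at most
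\[
H(k-1)+H+k\le3k^3
\]
arcs. Together with $\gamma$ it forms a closed walk, whose arcs, counted with multiplicity, can be partitioned into cycles. As $\gamma$ contains no cycle, each of these cycles uses one of the steps of the walk from $y$ to $x$. There are thus at most $3k^3$ cycles, and $\gamma$ has at most $3k^4$ arcs.
\end{proof}

We fix this choice of $\cC'$ and $D'$ for the rest of the paper.

\subsection{Prolonging a path by one arc}

In this section and the next one, $t$ is fixed.

\begin{lemma}\label{lem:russo}
For every $v$, the function $s\mapsto\rho_v(s)$ is non-decreasing, continuous and piecewise polynomial. For all but finitely many $s$,
\begin{equation}\label{eq:russo}
4\,\rho_v(s)\bigl(1-\rho_v(s)\bigr)\le\sum_{x\in V\cup\{*\}}I_v(x;s)=\theta\,\rho_v'(s).
\end{equation}
\end{lemma}

\begin{proof}
Monotonicity is clear from \eqref{eq:adm}. By inclusion-exclusion over the paths starting at $v$, the indicator $Z$ of $\mathbf E_v(s)$ is a finite linear combination of products
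\[
\prod_{x\in J}\mathbf 1_{\{U_x\le s+a_x\}},
\]
in which the coefficients, the sets $J\subseteq V\cup\{*\}$ and the numbers $a_x$ do not depend on $s$. The expectation of such a product is $\prod_{x\in J}G(s+a_x)$, where $G$ is the distribution function of a mark. It is continuous and piecewise polynomial in $s$. For $y\notin\{0,\theta\}$ we have
\[
\theta\,G'(y)=\mathbf 1_{\{0\le y\}}-\mathbf 1_{\{\theta\le y\}}.
\]
The product rule and linearity now give the equality in \eqref{eq:russo}.

The Efron--Stein inequality \cite{ES,St} states that a square integrable function $Z$ of independent variables $(U_x)$ satisfies
\[
\Var(Z)\le\sum_x\E\bigl[\Var\bigl(Z\mid(U_y)_{y\ne x}\bigr)\bigr].
\]
In our case the conditional variance is at most $1/4$. By monotonicity, it vanishes unless $Z$ takes different values at $U_x=0$ and at $U_x=\theta$, which has probability $I_v(x;s)$. Since $\Var(Z)=\rho_v(s)(1-\rho_v(s))$, the inequality in \eqref{eq:russo} follows.
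\end{proof}

\begin{lemma}\label{lem:arc}
Let $uv$ be an arc of $D'$ with weight $a$, and let $0\le s<\theta-c$. Then
\begin{equation}\label{eq:arc}
\rho_v(s+a)-\rho_u(s)\le I_u(v;s)+I_v(u;s+a).
\end{equation}
\end{lemma}

\begin{proof}
Set $U_u=\theta$ and $U_v=0$, and suppose that $(v_0,\dots,v_r)$ is an $(s+a,t)$-admissible path with $v_0=v$. If $u=v_i$ for some $i\ge1$, then $(v_0,\dots,v_i)$ and the arc $uv$ form a cycle, so that $a+w_i\le c$. Admissibility would then give
\[
\theta=U_u\le s+a+w_i\le s+c<\theta.
\]
Hence the path avoids $u$, and $(u,v_0,\dots,v_r)$ is a path. The weight from its start to $v_i$ is $a+w_i$, and $U_v=0\le s+a$. So this longer path is $(s,t)$-admissible.

The event $\mathbf E_v(s+a)$ does not depend on $U_v$, and $\mathbf E_u(s)$ does not depend on $U_u$. Integrating over the other marks, we get
\[
\P\bigl(\mathbf E_v(s+a)\mid U_u=\theta\bigr)\le\P\bigl(\mathbf E_u(s)\mid U_v=0\bigr).
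\]
By monotonicity in the marks, the left-hand side is at least $\rho_v(s+a)-I_v(u;s+a)$, and the right-hand side is at most $\rho_u(s)+I_u(v;s)$.
\end{proof}

\subsection{Undecided cycles in a dense family}

The \emph{density} of a non-empty family $\cA\subseteq\cC'$ is $w(\cA)/|V(\cA)|$. We call $\cA$ \emph{balanced} if none of its non-empty subfamilies has larger density. Every non-empty family contains a balanced one that is at least as dense, namely any subfamily of maximum density.

\begin{lemma}\label{lem:undecided}
Let $\cA\subseteq\cC'$ be a balanced family of density $\lambda\ge4\theta$. For every $t$, the cycles of $\cA$ that are undecided at $t$ have total weight at most $12\cdot2^{-L}\,w(\cA)$.
\end{lemma}

\begin{proof}
Let $Y\subseteq V(\cA)$. Since $\cA$ is balanced, its cycles that avoid $Y$ have total weight at most $\lambda(|V(\cA)|-|Y|)$. Those that meet $Y$ therefore have total weight at least $\lambda|Y|$. Given $f:V(\cA)\to[0,\infty)$, we apply this to $Y=\{f>y\}$ and integrate over $y\ge0$ to get
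\begin{equation}\label{eq:balanced}
\lambda\sum_{v\in V(\cA)}f(v)\le\sum_{C\in\cA}w(C)\max_{v\in C}f(v).
\end{equation}

For $0\le j\le L$, consider the open interval
\[
B_j=(\alpha_j,\beta_j)=(c+jb,\ \theta-c-jb).
\]
These intervals decrease with $j$, and $B_L=(\theta/3,2\theta/3)$ by \eqref{eq:const}. For a vertex $v$ and a cycle $C\in\cA$, define
\[
\mu_j(v)=\rho_v(\beta_j)-\rho_v(\alpha_j),\qquad
\Lambda_j(C)=\sum_{uv\in C}\int_{B_j}\bigl(I_u(v;s)+I_v(u;s)\bigr)\,\mathrm ds,
\]
where the sum runs over the arcs of $C$. We also put $M_j=\sum_{v\in V(\cA)}\mu_j(v)$.

The cycles of $\cA$ are arc-disjoint and $D$ has no repeated arcs. So for given $v$ and $x$, the function $I_v(x;\cdot)$ appears at most twice in $\sum_{C\in\cA}\Lambda_j(C)$: once for the arc $vx$ and once for the arc $xv$. The equality in \eqref{eq:russo} then yields
\begin{equation}\label{eq:budget}
\sum_{C\in\cA}\Lambda_j(C)\le2\theta M_j.
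\end{equation}

\medskip

Next we go once around a cycle. Let $j<L$, let $C\in\cA$, and let $v$ be any vertex of $C$. Write $C$ as $v=v_0,v_1,\dots,v_r=v$, let $w_i$ be the weight of its first $i$ arcs, and put $p=w(C)\le b$. If $s\in(\alpha_{j+1}-p,\beta_{j+1})$, then all the numbers $s+w_i$ belong to $B_j$. We can thus apply \eqref{eq:arc} to the arc $v_iv_{i+1}$ at the point $s+w_i$. Summing over $i$ gives
\[
\rho_v(s+p)-\rho_v(s)\le\sum_{i=0}^{r-1}\bigl(I_{v_i}(v_{i+1};s+w_i)+I_{v_{i+1}}(v_i;s+w_{i+1})\bigr).
\]
Integrate over $s\in(\alpha_{j+1}-p,\beta_{j+1})$. The right-hand side gives at most $\Lambda_j(C)$. The left-hand side gives
\[
\int_{\beta_{j+1}}^{\beta_{j+1}+p}\rho_v(s)\,\mathrm ds-\int_{\alpha_{j+1}-p}^{\alpha_{j+1}}\rho_v(s)\,\mathrm ds\ \ge\ p\,\mu_{j+1}(v),
\]
because $\rho_v$ is non-decreasing. We have shown that
\begin{equation}\label{eq:gain}
w(C)\max_{v\in C}\mu_{j+1}(v)\le\Lambda_j(C).
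\end{equation}

Combining \eqref{eq:balanced}, \eqref{eq:gain} and \eqref{eq:budget}, we find $\lambda M_{j+1}\le2\theta M_j$, and so $M_{j+1}\le M_j/2$. As $M_0\le|V(\cA)|$, another use of \eqref{eq:budget} gives
\begin{equation}\label{eq:small}
\sum_{C\in\cA}\Lambda_{L-1}(C)\le2\theta\cdot2^{1-L}\,|V(\cA)|\le2^{-L}\,w(\cA).
\end{equation}

\medskip

In view of \eqref{eq:small}, it remains to show that every undecided cycle $C\in\cA$ satisfies $\Lambda_{L-1}(C)\ge w(C)/12$. Suppose on the contrary that
\begin{equation}\label{eq:contrary}
\Lambda_{L-1}(C)<\frac{w(C)}{12}\le\frac{\theta}{36}.
\end{equation}
Since $C$ is undecided, it has vertices $u$ and $v$, possibly equal, with $\bar\rho_u\le2/3$ and $\bar\rho_v\ge1/3$.

Let $xy$ be an arc of $C$ with weight $a$, and let $s\in B_L$. Then $s+a\in B_{L-1}$, and by monotonicity and \eqref{eq:arc},
\[
\rho_y(s)-\rho_x(s)\le I_x(y;s)+I_y(x;s+a).
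\]
We average this over $s\in B_L$ and sum along $C$ from $u$ to $v$. With \eqref{eq:contrary}, this gives
\[
\bar\rho_v-\bar\rho_u\le\frac3\theta\,\Lambda_{L-1}(C)<\frac1{12},
\]
so that $1/4\le\bar\rho_u\le2/3$. By \eqref{eq:gain} and \eqref{eq:contrary} we also have $\mu_L(u)<1/12$. It follows that $1/6\le\rho_u(s)\le3/4$ for all $s\in B_L$, and so $\rho_u(1-\rho_u)\ge5/36$ on $B_L$. Integrating \eqref{eq:russo} over $B_L$, we obtain
\[
\mu_L(u)\ge\frac\theta3\cdot\frac4\theta\cdot\frac5{36}=\frac5{27}>\frac1{12},
\]
which is a contradiction.
\end{proof}

\subsection{Proof of Theorem~\ref{th:main}}\label{sec:end}

We now let $t$ vary. Given $s$ and the marks of the vertices, the event $\mathbf E_v(s,t)$ has the form $\{U_*\le q-t\}$, where $q$ does not depend on $t$. Hence $\bar\rho_v$ is non-increasing and
\begin{equation}\label{eq:lip}
|\bar\rho_v(t)-\bar\rho_v(t')|\le|t-t'|/\theta.
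\end{equation}
For $s\ge0$, the path reduced to $v$ is always $(s,-\theta)$-admissible, so $\bar\rho_v(-\theta)=1$. Every arc lies on a cycle and thus has weight at most $c$. By Lemma~\ref{lem:layers}, every path of $D'$ then has weight at most $3k^4c\le k^4\theta$, so $\bar\rho_v((k^4+1)\theta)=0$. We can therefore choose for each vertex $v$ a pinning point
\[
t_v\in J_0:=[-\theta,\ (k^4+1)\theta]\qquad\text{with}\qquad\bar\rho_v(t_v)=\frac12.
\]

Suppose, for a contradiction, that $w(\cC')\ge8\theta n$. Put $\eta=12\cdot2^{-L}$. By \eqref{eq:const} we have $\eta\le1/(2N)$, and hence
\begin{equation}\label{eq:dense}
8\theta(1-\eta)^i\ge4\theta\qquad\text{for }0\le i\le N.
\end{equation}
For $0\le i\le N$, we construct an interval $J_i$ of length $2^{-i}(k^4+2)\theta$ and a balanced family $\cA_i\subseteq\cC'$ of density at least $8\theta(1-\eta)^i$, such that $t_v\in J_i$ for every $v\in V(\cA_i)$. The survival probabilities always refer to $D'$ and do not change during the construction.

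Let $\cA_0$ be a subfamily of $\cC'$ of maximum density. Suppose that $J_i$ and $\cA_i$ have been constructed for some $i<N$, and let $t$ be the midpoint of $J_i$. The cycles of $\cA_i$ that are decided at $t$ form two families. In the first one, every vertex has $\bar\rho_v(t)>2/3$, and so $t_v>t$. In the second one, every vertex has $\bar\rho_v(t)<1/3$, and so $t_v<t$.

These two families have disjoint vertex sets, contained in $V(\cA_i)$. By \eqref{eq:dense} and Lemma~\ref{lem:undecided}, their total weight is at least $(1-\eta)\,w(\cA_i)$. One of them is therefore non-empty and has density at least $8\theta(1-\eta)^{i+1}$. We let $\cA_{i+1}$ be a subfamily of it of maximum density, and we let $J_{i+1}$ be the corresponding half of $J_i$.

Since $2^N\ge4k^4\ge3(k^4+2)$, the interval $J_N$ has length at most $\theta/3$. Let $t$ be its midpoint. By \eqref{eq:lip}, every $v\in V(\cA_N)$ satisfies $1/3\le\bar\rho_v(t)\le2/3$. All the cycles of $\cA_N$ are thus undecided at $t$. As $\eta<1$, this contradicts Lemma~\ref{lem:undecided}.

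We conclude that $w(\cC')<8\theta n$, and Lemma~\ref{lem:layers} gives
\[
w(D)\le16\,\theta n=48\,n\,(c+Lb).
\]
Finally, $N\le3+4\log k\le7\log k$, so that $L\le1+\log(168\log k)\le9+\log\log k$. Since $b\le c$, we have $c+Lb\le10\,c+b\log\log k$, and the theorem follows. \qed

\begin{thebibliography}{99}

\bibitem{BS} B. Bollob\'as and A. D. Scott, \emph{A proof of a conjecture of Bondy concerning paths in weighted digraphs}, J. Combin. Theory Ser. B \textbf{66} (1996), 283--292.

\bibitem{CMW} M. Christoph, A. M\"uyesser and Y. Wigderson, \emph{Robustness and hyperstability for the Erd\H{o}s--Gallai theorem}, arXiv:2607.02483 (2026).

\bibitem{ES} B. Efron and C. Stein, \emph{The jackknife estimate of variance}, Ann. Statist. \textbf{9} (1981), 586--596.

\bibitem{EFM} N. Enriquez, G. Faraud and L. M\'enard, \emph{Limiting shape of the Depth First Search tree in an Erd\H{o}s--R\'enyi graph}, arXiv:1704.00696 (2017).

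\bibitem{EG} P. Erd\H{o}s and T. Gallai, \emph{On maximal paths and circuits of graphs}, Acta Math. Acad. Sci. Hungar. \textbf{10} (1959), 337--356.

\bibitem{HMSSY} H. Huang, J. Ma, A. Shapira, B. Sudakov and R. Yuster, \emph{Large feedback arc sets, high minimum degree subgraphs, and long cycles in Eulerian digraphs}, Combin. Probab. Comput. \textbf{22} (2013), 859--873.

\bibitem{JST} O. Janzer, B. Sudakov and I. Tomon, \emph{Long directed paths in Eulerian digraphs}, preprint (2021).

\bibitem{KLM} C. Knierim, M. Larcher and A. Martinsson, \emph{Note on long paths in Eulerian digraphs}, Electron. J. Combin. \textbf{28} (2021).

\bibitem{KLMN} C. Knierim, M. Larcher, A. Martinsson and A. Noever, \emph{Long cycles, heavy cycles and cycle decompositions in digraphs}, J. Combin. Theory Ser. B \textbf{148} (2021), 125--148.

\bibitem{KS} M. Krivelevich and B. Sudakov, \emph{The phase transition in random graphs: a simple proof}, Random Structures Algorithms \textbf{43} (2013), 131--138.

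\bibitem{O} OpenAI, \emph{A linear cycle-and-edge decomposition of every graph}, preprint, github.com/openai/math (2026).

\bibitem{R} L. Russo, \emph{On the critical percolation probabilities}, Z. Wahrsch. Verw. Gebiete \textbf{56} (1981), 229--237.

\bibitem{St} J. M. Steele, \emph{An Efron--Stein inequality for nonsymmetric statistics}, Ann. Statist. \textbf{14} (1986), 753--758.

\end{thebibliography}

\end{document}
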